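\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newtheorem*{claim*}{Claim}
\newtheorem*{teo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\inv}{^{-1}}
\newcommand{\ee}{\mathrm e}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}

\title[Mixing in quasirandom groups]{Mixing for progressions of every length in quasirandom groups}
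\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that progressions $(x,xg,\ldots,xg^{k-1})$ of any fixed length mix in all finite quasirandom groups. This answers a question of Gowers for every $k$, extending the theorem of Bhangale, Harsha and Roy for $k=3$. The main step is that a bounded function of mean zero on a quasirandom group is Gowers uniform on most cosets of a random cyclic subgroup. As a consequence, weakly random types in an ultra-quasirandom group can be amalgamated along progressions of every length.
\end{abstract}

\maketitle

\section*{Introduction}

The theorems of Roth \cite{Ro53} and Szemer\'edi \cite{Sz75} guarantee that a dense set of integers contains arithmetic progressions of length three, respectively of any given length. The density of the set does not determine how many there are. A set defined by linear or polynomial phases may contain many more, or many fewer, progressions than a random set of the same size.

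In an arbitrary group, a progression of length $k$ is a tuple $(x,xg,\ldots,xg^{k-1})$. Gowers \cite{Go08} singled out the finite groups in which the linear obstruction is absent: a finite group is \emph{$D$-quasirandom} if its non-trivial irreducible representations all have dimension at least $D$. He proved that for large $D$ the equation $xy=z$ has the expected number of solutions in any three dense sets, and he asked about progressions. We state the problem in the general form recorded in \cite{Ta13, BHR22}.

\begin{question}
Fix $k\ge 3$ and let $A_0,\ldots,A_{k-1}$ be subsets of a $D$-quasirandom group. Does the proportion of pairs $(x,g)$ with $xg^i\in A_i$ for all $i$ equal the product of the densities of the $A_i$, up to an error which tends to $0$ as $D\to\infty$?
\end{question}

For $k=3$ the answer is positive. This was shown by Tao \cite{Ta13} for $\mathrm{SL}_d(\mathbb F_q)$ with $d$ fixed, by Peluse \cite{Pe18} for non-abelian finite simple groups, and by Bhangale, Harsha and Roy \cite{BHR22} in general. Their proofs use the Cauchy--Schwarz inequality in a way which, as Tao points out, makes longer patterns more complicated instead of simpler. For $k\ge4$, the only published mixing result we know of is Tao's theorem for four-term progressions in $\mathrm{SL}_2(\mathbb F_q)$ whose step $g$ is diagonalizable over $\mathbb F_q$. The mere existence of a non-trivial progression is a different matter, since it can be sought inside a coset of a subgroup; see \cite{Sa26} for recent bounds.

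We answer the question for all lengths and all quasirandom groups (Corollary \ref{C:finite}).

\begin{teo}
For every $k\ge 2$ and $\epsilon>0$ there is some $D$ such that, for every finite $D$-quasirandom group $G$ and all functions $f_0,\ldots,f_{k-1}$ from $G$ to the complex unit disc,
\[
\E_{g\in G}\left|\E_{x\in G}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\E_{x\in G}f_i(x)\right|\le\epsilon .
\]
\end{teo}

No relation between $D$ and $|G|$ is assumed. The proof uses ultraproducts, as in Bergelson and Tao \cite{BT14}, together with the classification of finite simple groups. It gives no explicit rate, so it does not yield the power saving conjectured in \cite{Ta13} for $\mathrm{SL}_d(\mathbb F_q)$. Martin-Pizarro and Palac\'in \cite{MPP} solved the amalgamation problem for weakly random types in ultra-quasirandom groups when the conditions are given by products of distinct variables. The Main Theorem solves it for progressions (Theorem \ref{T:types}), where one variable is repeated.

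The proof exploits the fact that a coset $x\langle g\rangle$ is also a coset $\langle h\rangle x$, while left and right translations commute. Averaging over the generators of $\langle g\rangle$, with the $W$-trick of Green and Tao \cite{GT10}, reduces the problem to Gowers uniformity on such cosets. The degree-lowering method of Peluse and Prendiville \cite{Pe19,PP24} then turns a failure of uniformity into a function which is polynomial on a positive proportion of the cubes in these cosets. From it we construct a phase which is exactly polynomial along the powers of a positive proportion of the elements. This step works on the grids $h^ixg^j$, in the spirit of the self-correction of polynomials \cite{RS96} and of the concatenation theorems in \cite{TZ16}.

Such phases do exist along special elements: in $\mathrm{SL}_2(\mathbb F_p)$, a matrix entry of $xg^n$ is an affine function of $n$ whenever $g$ is unipotent. It remains to show that such elements are always rare. We do so with an argument on one-parameter subgroups, inspired by Nori \cite{No87}.

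Section \ref{S:setup} fixes the framework and Section \ref{S:char} contains the finite group theory. The analytic reductions are in Section \ref{S:lower}. Sections \ref{S:rank}, \ref{S:lines} and \ref{S:unip} form the core of the proof, and Section \ref{S:final} collects the consequences.

\section{Randomness and cubes}\label{S:setup}

Except in the finitary statements, $G$ denotes an \emph{ultra-quasirandom} group: an ultraproduct of non-trivial finite groups which, for every $D$, are almost all $D$-quasirandom. A set or function is \emph{internal} if it is an ultraproduct of sets or functions. We write $\E$ for internal averages and $a\approx b$ if $a-b$ is infinitesimal. A quantity is \emph{appreciable} if it is not infinitesimal. A \emph{bounded function} is an internal complex-valued function with a standard bound. Integers are standard, except for $m=|G|$ and the elements of $\Z/m\Z$. We put $[N]=\{1,\ldots,N\}$, $\ee(\theta)=e^{2\pi i\theta}$ and $g^a=a\inv ga$.

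The Loeb measure on each power of $G$ is denoted by $\mu$. It is preserved by internal bijections and satisfies Fubini's theorem. Every measurable set agrees with an internal set up to a null set, and it is approximated from within by internal sets. See \cite{BT14} for these matters.

\begin{fact}\label{F:gowers}\textup{(}\cite{Go08}\textup{)}
Given bounded functions $f$ and $f'$, for almost every $a$ both $\E_x f(x)f'(ax)$ and $\E_xf(x)f'(xa)$ are infinitely close to $\E f\,\E f'$.
\end{fact}

\begin{remark}\label{R:sides}
If $h=xgx\inv$, then $xg^n=h^nx$ for all $n$, and the map $(x,g)\mapsto(x,h)$ preserves $\mu$. Every statement about the sequences $(xg^n)_n$ has therefore an equivalent \emph{left form}, about the sequences $(h^nx)_n$.
\end{remark}

Let $\cC$ be complex conjugation. With $t$ ranging over $(\Z/m\Z)^s$ and $\omega$ over $\{0,1\}^s$, set
\[
\|f\|_{s,g}^{2^s}=\E_{x,t}\prod_\omega \cC^{|\omega|}f(xg^{\omega\cdot t})
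\qquad\text{and}\qquad
\|f\|_s^{2^s}=\E_g\|f\|_{s,g}^{2^s}.
\]
Thus $\|f\|_s^{2^s}$ is the average of the $2^s$-th power of the Gowers $U^s$-norm of $n\mapsto f(xg^n)$. Given tuples $t^0$ and $t^1$, write $t^\omega=(t_1^{\omega_1},\ldots,t_s^{\omega_s})$. The sum of the coordinates of $t$ is $\Sigma t$.

\begin{fact}\label{F:CS}\textup{(}\cf \cite[Appendix B]{GT10}\textup{)}
\begin{enumerate}[(a)]
\item If $|b_i|\le1$ and $b_i(t)$ does not depend on $t_i$, then
\[
\Big|\E_tF(t)\prod_{i\le s}b_i(t)\Big|^{2^s}\le\E_{t^0,t^1}\prod_\omega\cC^{|\omega|}F(t^\omega).
\]
\item If all $|f_\omega|\le 1$, then $|\E_{x,t}\prod_\omega f_\omega(xg^{\omega\cdot t})|\le\min_\omega\|f_\omega\|_{s,g}$.
\item Let $t_i^0$ and $t_i^1$ be chosen independently according to probability measures $\nu_i$. The quantity $\E_{x,t^0,t^1}\prod_\omega\cC^{|\omega|}f(xg^{\Sigma t^\omega})$ does not increase when some $\nu_i$ is convolved with another probability measure. In particular, it is at least $\|f\|_{s,g}^{2^s}$.
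\end{enumerate}
\end{fact}
For (c), note that this quantity is an average of terms $\E_x|\E_{n\sim\nu_i}F(xg^n)|^2$ in which $F$ does not depend on $\nu_i$.

Below, $Z$ is always an ultraproduct of finite abelian groups, and $Z_\Q=Z\otimes\Q$ is its tensor product as an abstract group. A \emph{section} is a function $G\to Z_\Q$ some positive integer multiple of which comes from an internal function $G\to Z$. Every linear relation among values of sections is a countable union of internal conditions, so it is measurable. An \emph{atom} of a function is a value which it takes on a set of positive measure. There are only countably many atoms.

We will prove the following three properties by a simultaneous induction.

\begin{definition}
\begin{itemize}
\item[$(\mathrm M_k)$] For all distinct integers $n_1,\ldots,n_k$ and all bounded functions $f_j$, we have $\E_{x,g}\prod_jf_j(xg^{n_j})\approx\prod_j\E f_j$.
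\item[$(\mathrm U_s)$] For every bounded function $f$, we have $\|f\|_s\approx|\E f|$.
\item[$(\mathrm A_s)$] For every internal $\xi:G\to Z$ and almost every $(x,g)$, if
\[
\sum_\omega(-1)^{|\omega|}\xi(xg^{\omega\cdot t})=0
\]
for an appreciable proportion of the $t$ in $(\Z/m\Z)^s$, then $\xi(x)$ is an atom of $\xi$.
\end{itemize}
\end{definition}

Random points $x_1,\ldots,x_p$ of $G$, defined on an internal probability space, are \emph{weakly independent} if $\E\prod_j f_j(x_j)\approx\prod_j\E f_j$ for all bounded functions $f_j$.

\begin{lemma}\label{L:indep}
Let $x_1,\ldots,x_p$ be weakly independent. Let $\phi_1,\ldots,\phi_p$ be internal functions to $Z$, or sections, and let $K$ be a countable subset of their target. Almost surely, if $\sum_j\phi_j(x_j)\in K$, then each $\phi_j(x_j)$ is an atom of $\phi_j$.
\end{lemma}
\begin{proof}
Passing to integer multiples, we may assume that the $\phi_j$ are internal and that $K=\{\kappa\}$. Let $A$ be an internal set on which no value of $\phi_1$ is an atom. Average over the internal characters $\chi$ of $Z$. The probability that $x_1\in A$ and $\sum_j\phi_j(x_j)=\kappa$ is, up to an infinitesimal, at most $\E_\chi|\E_x1_A(x)\chi(\phi_1(x))|$. The square of this is at most the probability that two random points lie in $A$ and have the same image under $\phi_1$, which is infinitesimal.
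\end{proof}

\section{Characters and powers}\label{S:char}

In this section the groups are finite, until Corollary \ref{C:two}. Fix $n\ge1$ and assume $D\ge2$, so that $D$-quasirandom groups are perfect. For a character $\chi$, put
\[
\beta(\chi)=\E_g\frac{|\chi(g^n)|}{\chi(1)}.
\]

\begin{theorem}\label{T:char}
The supremum of $\beta(\chi)$, over all non-trivial irreducible characters $\chi$ of all $D$-quasirandom groups, tends to $0$ as $D\to\infty$.
\end{theorem}

\begin{fact}\label{F:simple}
Let $L$ be a non-abelian finite simple group.
\begin{enumerate}[(a)]
\item \cite[Theorem A]{LT24} If $L$ is of Lie type and $\chi$ is irreducible, then $|\chi(y)|\le\chi(1)^{1-c\log|y^L|/\log|L|}$ for an absolute constant $c>0$.
\item \cite{LS12} There is $\eta=\eta(n)>0$ such that, if $L$ is large, the fibers of $g\mapsto g^n$ have size at most $|L|^{1-\eta}$.
\item \cite{FG12,LaSe74} If $L$ is of Lie type, it has $|L|^{o(1)}$ conjugacy classes as its rank tends to infinity. If the rank is bounded, its non-trivial irreducible characters have degree at least a fixed positive power of $|L|$.
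\item \cite[Theorem 1.3]{LS08} If $y$ in $S_\ell$ has $\ell^{o(1)}$ fixed points, then $|\chi(y)|\le\chi(1)^{1/2+o(1)}$ uniformly over the irreducible characters $\chi$ of $S_\ell$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{L:quasisimple}
Let $\epsilon(D)$ be the supremum of $\beta(\chi)$ over the non-trivial irreducible characters of quasisimple groups $L$ with $L/Z(L)$ being $D$-quasirandom. Then $\epsilon(D)\to0$.
\end{lemma}
\begin{proof}
The function $|\chi|^2$ is a character of $L/Z(L)$ of degree greater than $D$, and it contains the trivial character once. We may therefore assume that $L$ is simple, and so alternating or of Lie type.

In Lie type, it suffices by Fact \ref{F:simple}(a) to show that the class of $g^n$ has size at least $|L|^\delta$ with probability $1-o(1)$, for a fixed $\delta>0$. If the rank is large in terms of $\eta$, at most $|L|^{2\eta/3}$ elements lie in classes of size less than $|L|^{\eta/3}$, and (b) applies. For the remaining ranks, every non-trivial class is large enough by (c), and $g^n\ne1$ with probability $1-o(1)$ by (b).

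In $A_\ell$, the expected number of fixed points of $g^n$ is at most $2n$. With probability $1-o(1)$ the permutation $g$ has a cycle of even length. Then $g^n$ has an even cycle or two cycles of equal length, so its $S_\ell$-class does not split in $A_\ell$. On such a class the character ratios of $A_\ell$ are character ratios of $S_\ell$, and (d) applies.
\end{proof}

Write $\fpr(y)$ for the proportion of points fixed by a permutation $y$. Let $\alpha(\ell)$ be the supremum of $\E_g\fpr(g^n)$ over all transitive actions of $D$-quasirandom groups on at least $2$ and at most $\ell$ points, or $0$ if there are none. Such an action has more than $D$ points. If $\chi$ is induced from a proper subgroup, then $|\chi(y)|/\chi(1)$ is at most the proportion of its cosets fixed by $y$, so
\begin{equation}\label{E:induced}
\beta(\chi)\le\alpha(\chi(1)).
\end{equation}

\begin{lemma}\label{L:homog}
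Let $G$ be $D$-quasirandom, with a normal subgroup $N$ which is a central product of $k$ quasisimple groups permuted transitively by $G$. Let $\chi$ be an irreducible character whose restriction to $N$ is a multiple of a non-trivial irreducible character. If $k=1$, then $\beta(\chi)\le\epsilon(D)$. Otherwise $k>D$, $2^k\le\chi(1)$ and $\beta(\chi)\le\alpha(k)+2^{-k/2}$.
\end{lemma}
\begin{proof}
If $k=1$, then $G=NC_G(N)$, since $G$ is perfect and $\operatorname{Out}(N)$ is solvable by the classification. So $\chi$ is a product of characters of the two commuting factors, and Lemma \ref{L:quasisimple} applies.

Otherwise the representation has the form $W_1\otimes\cdots\otimes W_k\otimes W'$, where the $i$-th factor of $N$ acts irreducibly on $W_i$ and $\dim W_i\ge2$. An element $y$ acts by a tensor product of unitary maps which permute the $W_i$ as $y$ permutes the factors. A cycle of length $j$ contributes a factor of at most $2^{1-j}$ to the normalized trace. By convexity,
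\[
|\chi(y)|/\chi(1)\le2^{-k(1-\fpr(y))/2}\le\fpr(y)+2^{-k/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:fpr}
The quantity $\alpha=\sup_\ell\alpha(\ell)$ tends to $0$ as $D\to\infty$.
\end{lemma}
\begin{proof}
Let $\delta_j=2^{-(j-1)/2}+1/j$ if $j$ is a perfect power, and $\delta_j=2^{-(j-1)/2}$ otherwise. The series $\sum\delta_j$ converges. We show by induction that
\[
\alpha(\ell)\le\Psi(\ell):=\epsilon(D)+1/D+\sum_{D<j\le\ell}\delta_j .
\]
Consider an action of $G$ on $\ell$ points. We may assume it is faithful and primitive, because passing to a system of blocks does not decrease $\fpr$. A minimal normal subgroup $N$ is then transitive, so it acts non-trivially in each non-trivial constituent $\chi$ of the permutation character. Moreover $\E_g\fpr(g^n)\le1/\ell+\max_\chi\beta(\chi)$.

If $N$ is non-abelian simple, then $G=N\times C_G(N)$ and Lemma \ref{L:homog} gives the bound $1/\ell+\epsilon(D)$. Otherwise $\ell$ is a perfect power. Indeed, if $N$ is abelian then $\ell=p^e$, and $e\ge2$ since $G$ is perfect. If $N$ is a product of $k\ge2$ non-abelian simple groups, then $k>D\ge2$ and this follows from the O'Nan--Scott theorem \cite[Chapter 4]{DM96}.

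It now suffices to show $\beta(\chi)\le\Psi(\ell-1)$. If $\chi$ is induced from a proper subgroup, use \eqref{E:induced}. If not, its restriction to $N$ is homogeneous by Clifford's theorem. Then $N$ is non-abelian, for an abelian $N$ is irreducible and non-central and so has no invariant non-trivial character. Lemma \ref{L:homog} gives $k+1\le2^k\le\ell-1$ and $\beta(\chi)\le\Psi(k)+2^{-k/2}\le\Psi(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:char}]
We may assume that $\chi$ is faithful and, by \eqref{E:induced} and Lemma \ref{L:fpr}, that it is not induced from a proper subgroup. Its restriction to every normal subgroup is then homogeneous, so abelian normal subgroups are central. Let $N$ be minimal among the non-central normal subgroups. Then $V=N/(N\cap Z(G))$ is a chief factor. If $V$ is non-abelian, then $N$ is perfect and Lemma \ref{L:homog} applies.

Suppose $V$ is abelian. Each $a$ in $N\setminus Z(G)$ is conjugate to $za$ for some central $z\ne1$, so $\chi(a)=0$. Averaging the operator of $y$ over its $N$-conjugates is an orthogonal projection which preserves the trace. Hence
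\[
\frac{|\chi(y)|^2}{\chi(1)^2}\le\E_{a\in N}\frac{\chi(y\inv y^a)}{\chi(1)}\le\frac{|C_V(y)|}{|V|}.
\]
The second center of a perfect group is its center, so every non-zero vector of $V$ has a non-trivial orbit. Therefore $\beta(\chi)^2\le1/D+\alpha$.
\end{proof}

\begin{cor}\label{C:two}
Let $G$ be ultra-quasirandom and $n\ne0$.
\begin{enumerate}[(a)]
\item The properties $(\mathrm M_2)$ and $(\mathrm U_1)$ hold.
\item For $x,u,a,a'$ uniform and independent, the points $x(u^n)^a$ and $x(u^n)^{a'}$ are weakly independent.
\item Let $B$ be an internal conjugation-invariant set of positive measure and $U$ an internal conull subset of $B$. The operator $f\mapsto\E_{v\in U}f(\cdot\,v^n)$ has infinitesimal $L^2$-norm on the functions of mean zero.
\end{enumerate}
\end{cor}
\begin{proof}
Averaging right translation over the class of $y$ multiplies the $\chi$-isotypic component by $\chi(y)/\chi(1)$. Theorem \ref{T:char} thus gives $(\mathrm M_2)$, (b) and (c). If $|f|\le1$ and $\E f=0$, then Fact \ref{F:CS}(c) and $(\mathrm M_2)$ show that $\|f\|_1^2$ is at most $1/N$ plus an infinitesimal, for every $N$. This gives $(\mathrm U_1)$.
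\end{proof}

\section{On progressions and degree lowering}\label{S:lower}

\begin{prop}\label{P:vN}
For $k\ge3$, the property $(\mathrm U_{k-1})$ implies $(\mathrm M_k)$.
\end{prop}
\begin{proof}
By multilinearity and symmetry, we may assume that $|f_j|\le1$ and $\E f_1=0$. Let $\Lambda$ be the average in $(\mathrm M_k)$. Fix $w$ and let $W$ be the product of the primes up to $w$. On $\Z/m\Z$ consider the weight
\[
\nu(t)=\prod_{p\mid m,\ p>w}\frac p{p-1}\,1_{p\nmid 1+Wt}.
\]
It has mean $1$, and $g\mapsto g^{1+Wt}$ is a bijection of $G$ whenever $\nu(t)\ne0$. With $a_j=Wn_j$ and $F_j=f_j(\cdot\,g^{n_j})$, we get
\[
\Lambda=\E_{g,x,t}\,\nu(t)\prod_jF_j(xg^{a_jt}).
\]
The linear forms $t_0+\omega\cdot t$, for $\omega$ in $\{0,1\}^k$, are pairwise independent modulo every prime. So a product of $\nu$ over any subset of them has mean $\prod_p(1+O_k(p^{-2}))=1+O_k(1/w)$. Expanding, $\|\nu-1\|_{U^k}^{2^k}=O_k(1/w)$.

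Substitute $t_1+\cdots+t_k$ for $t$ and $xg^{-\sum a_it_i}$ for $x$. The $j$-th factor no longer depends on $t_j$. By Fact \ref{F:CS}(a), replacing $\nu$ by $1$ changes $\Lambda$ by at most $\|\nu-1\|_{U^k}$.

In the unweighted average, make the same substitution with $t_2,\ldots,t_k$ only. Put $s=k-1$ and $q=\prod_{j\ge2}|a_1-a_j|$. By Fact \ref{F:CS}(a) and (c), this average is at most $\E_g\|f_1\|_{s,g^q}$ in absolute value. The indicator function of a coset of $\langle g^q\rangle$ inside a coset of $\langle g\rangle$ is an average of linear phases, and these do not affect the $U^s$-norm, as $s\ge2$. Since the index is at most $q$, we obtain $\|f_1\|_{s,g^q}^{2^s}\le q^{s+1}\|f_1\|_{s,g}^{2^s}$. The unweighted average is thus infinitesimal by $(\mathrm U_s)$. Now let $w\to\infty$.
\end{proof}

The next proof follows the degree-lowering scheme of \cite{PP24}. What is specific to our setting is that the dual function is built from left translations, while it is differentiated on the right.

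\begin{prop}\label{P:lower}
For $s\ge2$, the properties $(\mathrm U_{s-1})$ and $(\mathrm A_s)$ imply $(\mathrm U_s)$.
\end{prop}
\begin{proof}
Otherwise there is a real $f$ with $|f|\le1$ and $\E f=0$ such that $\|f\|_s$ is appreciable. Set
\[
F(x)=\E_{h,\tau}\prod_{\omega\ne0}f(h^{\omega\cdot\tau}x),\qquad\tau\in(\Z/m\Z)^s .
\]
By Remark \ref{R:sides} we have $\E fF=\|f\|_s^{2^s}$, and $\|F\|_s$ is appreciable by Fact \ref{F:CS}(b). Fixing $\tau_s$ and using the same fact gives $|\E F|\le\|f\|_{s-1}\approx0$.

Fix $g$ for the moment. Let $t$ range over $(\Z/m\Z)^{s-2}$ and $\eta$ over $\{0,1\}^{s-2}$; for $s=2$ these are empty tuples. Put $F_t(x)=\prod_\eta F(xg^{\eta\cdot t})$. Choose $\theta_t(x)$ in $\Z/m\Z$, constant on each coset $x\langle g\rangle$, which maximizes the modulus of
\[
J_t(x)=\E_nF_t(xg^n)\,\ee(-\theta_t(x)n/m).
\]
Then $J_t(xg)=\ee(\theta_t(x)/m)J_t(x)$. By Parseval's identity,
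\[
\|F\|_{s,g}^{2^s}\le\E_{t,x}|J_t(x)|^2=\E_{t,x}F_t(x)\overline{J_t(x)}.
\]
Expand the factor $F(xg^{\Sigma t})$ of $F_t(x)$ as an average over $(h,\tau)$. Each of the other factors omits some $t_i$. Applying Fact \ref{F:CS}(a) in $t$, we see that
\[
\E_{g,t^0,t^1}\,\E_{x,h,\tau}\,\overline{J(x)}\prod_{\omega\ne0}f'(h^{\omega\cdot\tau}x)
\]
is appreciable, where $J=\prod_\eta\cC^{|\eta|}J_{t^\eta}$ and $f'(x)=\prod_\eta f(xg^{\Sigma t^\eta})$. By Fact \ref{F:CS}(b), the norm $\|J\|_s$ is appreciable for a set of $(g,t^0,t^1)$ of positive measure.

Fix such a triple and put $\Theta=\sum_\eta(-1)^{|\eta|}\theta_{t^\eta}$, so that $J(xg)=\ee(\Theta(x)/m)J(x)$. In the left form of $\|J\|_s^{2^s}$, replace $x$ by $xg^n$ and average over $n$. Only the cubes with $\sum_\omega(-1)^{|\omega|}\Theta(h^{\omega\cdot\tau}x)=0$ contribute. By $(\mathrm A_s)$, the function $|J|$ has positive integral on some level set of $\Theta$. As $|J|\le|J_{t^0}|$, the average
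\[
\E_{g,x,x',t^0,t^1}\,|J_{t^0}(x)J_{t^0}(x')|\,1_{\Theta(x)=\Theta(x')}
\]
is appreciable.

Fix $g,x,x',t^1$ and write $t=t^0$. The equation $\Theta(x)=\Theta(x')$ says that $\theta_t(x)-\theta_t(x')=\vartheta(t)$, where $\vartheta$ is a sum of functions each of which omits some $t_i$. When it holds,
\[
|J_t(x)J_t(x')|\le\E_j\Big|\E_n\,\ee(-\vartheta(t)n/m)\prod_\eta H_j(n+\eta\cdot t)\Big|,
\]
where $H_j(n)=F(xg^n)F(x'g^{n+j})$. For each real $H$ with $|H|\le1$, we have
\[
\E_t\Big|\E_n\,\ee(-\vartheta(t)n/m)\prod_\eta H(n+\eta\cdot t)\Big|^2\le\|H\|_{U^{s-1}}^2 .
\]
For $s=2$ this is trivial, since $\vartheta=0$. For $s\ge3$, expand the square with variables $n$ and $n+n'$. Fact \ref{F:CS}(a) bounds the average over $t$ by the $U^{s-2}$-norm of $H\cdot H(\cdot+n')$, and we then average over $n'$.

Write $x'g^j=ax$, so that $a$ is uniform and independent of $(x,g)$. We have shown that $\E_a\|F\cdot F(a\,\cdot)\|_{s-1}$ is appreciable. But by $(\mathrm U_{s-1})$ and Fact \ref{F:gowers}, this norm is infinitely close to $|\E F|^2\approx0$ for almost every $a$.
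\end{proof}

\section{Approximate polynomials and finite rank}\label{S:rank}

This section and the next two prove the following theorem.

\begin{theorem}\label{T:alg}
For $s\ge2$, the property $(\mathrm M_s)$ implies $(\mathrm A_s)$.
\end{theorem}

Assume from now on that $(\mathrm M_s)$ holds and that $(\mathrm A_s)$ fails for $\xi:G\to Z$. Put $d=s-1$. On $X=G\times G$, consider the measure-preserving map $T(x,g)=(xg,g)$. Let $\cG\subseteq X$ be the set of pairs at which $(\mathrm A_s)$ fails, so $\mu(\cG)>0$. The fiber of $\cA\subseteq X$ over $g$ is denoted by $\cA_g$.

\begin{lemma}\label{L:cubes}
For each $\cA\subseteq\cG$ of positive measure there is $c>0$ with the following property. For every $N$, with probability at least $c$ over $(x,g)$ in $X$ and $n^0,n^1$ in $[N]^s$, all the points $T^{\Sigma n^\omega}(x,g)$ lie in $\cA$ and $\sum_\omega(-1)^{|\omega|}\xi(xg^{\Sigma n^\omega})=0$.
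\end{lemma}
\begin{proof}
We may assume that $\cA$ is internal. With appreciable probability, $(x,g)$ lies in $\cA$ and the equation in $(\mathrm A_s)$ holds. Detect this equation with the characters $\chi$ of $Z$. By Fact \ref{F:CS}(b), the average $\E_{\chi,g}\|1_{\cA_g}\cdot\chi\circ\xi\|_{s,g}^{2^s}$ is appreciable. By Fact \ref{F:CS}(c), it is a lower bound for the required probability.
\end{proof}

\begin{fact}\label{F:FK}\textup{(}\cite{FK78}, with the usual averaging argument\textup{)}
Given $c>0$, $s$ and $L$, there is $c'>0$ such that, for large $N$, every subset of $[N]^s$ of density at least $c$ contains at least $c'N^{s+1}$ grids $p+n\{0,\ldots,L\}^s$ with $n$ in $[N]$.
\end{fact}

Let $\cA[M,n]$ be the set of $(x,g)$ such that $T^{nj}(x,g)\in\cA$ for all $|j|\le M$ and the sequence $(\xi(xg^{nj}))_{|j|\le M}$ has vanishing $s$-th differences.

\begin{lemma}\label{L:prog}
If $\cA\subseteq\cG$ has positive measure, then for all $M,r\ge1$,
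\[
\liminf_{N\to\infty}\E_{n\in[N]}\,\mu(\cA[M,rn])>0 .
\]
\end{lemma}
\begin{proof}
With probability at least $c/2$ over $(x,g,n^0)$, the set $Q$ of those $n^1$ which satisfy Lemma \ref{L:cubes} has density at least $c/2$. On $Q$, the function $n^1\mapsto\xi(xg^{\Sigma n^1})$ is a sum of functions each of which omits a variable. Suppose $Q$ contains the grid $p+rn\{0,\ldots,2M\}^s$. Taking one difference in each variable shows that $T^{\Sigma p+rnM}(x,g)$ lies in $\cA[M,rn]$. Now apply Fact \ref{F:FK} and the invariance of $\mu$.
\end{proof}

Let $\lambda:G\to Z_\Q$ be the section induced by $\xi$.

\begin{lemma}\label{L:torsion}
For almost every $(x,g)$ in $\cG$, the value $\lambda(x)$ is not an atom of $\lambda$.
\end{lemma}
\begin{proof}
Otherwise $q\xi(x)$ is constant on some $\cA\subseteq\cG$ of positive measure, for some $q\ge1$. Put $M=q\cdot s!$ and choose $n$ with $\mu(\cA[M,n])>0$. Since $q$ divides $\binom Mi$ for $1\le i<s$, Newton's formula gives $\xi(xg^{nM})=\xi(x)$ on this set. By $(\mathrm M_2)$ and Lemma \ref{L:indep}, the value $\xi(x)$ is almost surely an atom there, contrary to the definition of $\cG$.
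\end{proof}

The next lemma is finitary. We write $\Delta_n\phi(t)=\phi(t+n)-\phi(t)$, and $\Delta_{n}=\Delta_{n_1}\cdots\Delta_{n_j}$ for a tuple $n$. The use of additive quadruples goes back to Gowers \cite{Go01}.

\begin{lemma}\label{L:rank}
Given $j\ge0$ and $c>0$, there are $c'>0$ and $\rho$ with the following property. Let $\phi$ map $\Z$ to a $\Q$-vector space and let $I\subseteq[-N,N]$. Suppose that $\Delta_n\phi(t)=0$ for at least $cN^{j+1}$ tuples $(t,n)$ in $I\times[-N,N]^j$. Then $\phi$ maps some $c'N$ elements of $I$ into a subspace of dimension at most $\rho$.
\end{lemma}
\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. All implicit constants depend only on $j$ and $c$. The equation reads $\Delta_{n'}\phi(t)=\Delta_{n'}\phi(t+n_j)$, where $n'=(n_1,\ldots,n_{j-1})$. So there is a set $\mathcal N$ of $\gg N^{j-1}$ tuples $n'$ for which $\Delta_{n'}\phi$ takes some value $\kappa(n')$ at $\gg N$ points of $I$. It suffices to find $\gg N^{j-1}$ elements of $\mathcal N$ which $\kappa$ maps into a subspace $E$ of bounded dimension, for then the induction hypothesis applies to $\phi$ modulo $E$.

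Consider $\gg N$ elements of $\mathcal N$ on a line parallel to the $i$-th axis. Let $C$ be the graph of $\kappa$ on them, as a function of $n_i$. Let $C'$ be the graph on $[-2N,2N]$ of the function obtained from $\phi$ by applying the other $j-2$ differences. There are $\gg N^2$ solutions of $a+b=a'$ with $b\in C$ and $a,a'\in C'$. By the Cauchy--Schwarz inequality, $C$ contains $\gg N^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem, it has a subset of size $\gg N$ and bounded doubling, and this subset has bounded dimension by Freiman's lemma \cite[Chapters 2 and 5]{TV06}. Treating each direction in turn, we may shrink $\mathcal N$ by a bounded factor so that $\kappa$ has rank $O(1)$ on every axis-parallel line. Extend $\kappa$ by zero. The following claim finishes the proof.

\begin{claim*}
If a function $\kappa$ on $[-N,N]^i$ has rank at most $\rho_0$ on each axis-parallel line, then it maps all but a proportion $\epsilon$ of the points into a subspace whose dimension is bounded in terms of $i$, $\rho_0$ and $\epsilon$.
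\end{claim*}
Indeed, choose $a,a_1,\ldots,a_L$ in $[-N,N]$ and $b$ in $[-N,N]^{i-1}$ at random. By symmetry, $\kappa(a,b)$ lies outside the span of the $\kappa(a_l,b)$ with probability at most $\rho_0/(L+1)$. Take $L\ge2\rho_0/\epsilon$ and fix suitable $a_1,\ldots,a_L$. Apply induction on $i$ to these $L$ slices, with $\epsilon/2L$ in place of $\epsilon$.
\end{proof}

\begin{definition}
A measurable set $A\subseteq G$ is \emph{closed} if, for almost every $(x,g)$,
\[
\lambda(x)\in\spn\{\lambda(xg^n)\mid n\in\Z,\ xg^n\in A\}\quad\Longrightarrow\quad x\in A .
\]
\end{definition}

\begin{prop}\label{P:component}
There is an internal set $S\subseteq G$ with $\mu(\cG\cap(S\times G))>0$ such that every closed set is either null or conull in $S$.
\end{prop}
\begin{proof}
By Lemmas \ref{L:cubes} and \ref{L:rank}, there are $c>0$, $\rho$ and, for each $N$, a measurable choice of sets $I_N(x,g)\subseteq[sN]$ of expected size at least $cN$ with the following property. For $n$ in $I_N(x,g)$, the points $T^n(x,g)$ lie in $\cG$ and the values $\lambda(xg^n)$ span a space of dimension at most $\rho$.

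Choose $n$ uniformly in $[sN]$ and consider the law of $(T^n(x,g),I_N(x,g)-n)$ on $X\times\{0,1\}^\Z$. Its first marginal is $\mu$. Hence an ultralimit in $N$, taken on products of a measurable set and a cylinder, defines a probability measure $\hat\mu$. It is invariant under the product $\hat T$ of $T$ and the shift. The event $H$ that $0$ belongs to the second coordinate has positive measure and lies above $\cG$. Along almost every $\hat T$-orbit, the values of $\lambda(x)$ at the visits to $H$ span a space of dimension at most $\rho$.

Replace $H$ by a subset of positive measure for which the least such bound $\rho$ is as small as possible. If $H'\subseteq H$ is measurable, then on almost every orbit meeting $H'$ the visits to $H'$ already span a space of dimension $\rho$. Otherwise we could restrict $H'$ to the orbits where the dimension is smaller.

Call $A\subseteq G$ \emph{saturated} if, on almost every orbit, either all or none of the visits to $H$ satisfy $x\in A$. Taking $H'=H\cap\{x\in A\}$ shows that closed sets are saturated. The saturated sets form a $\sigma$-algebra. Choose $n\ge1$ with $\hat\mu(H\cap\hat T^{-n}H)>0$. If countably many disjoint saturated sets $A_i$ contain almost all of $H$ above them, then $(\mathrm M_2)$ gives
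\[
\hat\mu(H\cap\hat T^{-n}H)\le\sum_i\mu\{(x,g)\mid x\in A_i,\ xg^n\in A_i\}=\sum_i\mu(A_i)^2 .
\]
So the $A_i$ cannot all be arbitrarily small, and $H$ is not carried by the non-atomic part of this $\sigma$-algebra. Take for $S$ an atom of the $\sigma$-algebra above which $H$ has positive measure, modified on a null set to make it internal.
\end{proof}

For a subgroup $\Gamma$ of $G$, set $\mathcal O_\Gamma(x,g)=\{(\gamma x\gamma',g^{\gamma'})\mid\gamma,\gamma'\in\Gamma\}$.

\begin{prop}\label{P:span}
Let $\cA\subseteq S\times G$ have positive measure. There are a countable subgroup $\Gamma$ and an internal conjugation-invariant set $B$ such that $\cA\subseteq S\times B$ up to a null set and, for almost every $(x,g)$ in $S\times B$,
\begin{equation}\label{E:span}
\lambda(x)\in\spn\{\lambda(x')\mid(x',g')\in\cA\cap\mathcal O_\Gamma(x,g)\}.
\end{equation}
\end{prop}
\begin{proof}
Let $\cA^\Gamma\subseteq X$ be the set on which \eqref{E:span} holds. Choose a countable $\Gamma$ maximizing its measure. For every $h$, the set $\cA^{\langle\Gamma,h\rangle}$ then agrees with $\cA^\Gamma$ up to a null set. So, for almost every $(x,g)$, if $\lambda(x)$ is in the span of those $\lambda(h^nx)$ with $(h^nx,g)\in\cA^\Gamma$, then $(x,g)\in\cA^\Gamma$. By Fubini and Remark \ref{R:sides}, the set $\{x\mid(x,g)\in\cA^\Gamma\}$ is closed for almost every $g$. The same argument with $xh^n$ in place of $h^nx$ shows that $\{x\mid(x,g^x)\in\cA^\Gamma\}$ is closed for almost every $g$.

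By Proposition \ref{P:component}, there are measurable sets $B$ and $B'$ such that, for almost every $(x,g)$ in $S\times G$,
\[
(x,g)\in\cA^\Gamma\iff g\in B\iff xgx\inv\in B' .
\]
Thus $1_B(g)=1_B(g^{x\inv x'})$ for almost all $g$ in $G$ and $x,x'$ in $S$. By Fact \ref{F:gowers}, this gives $1_B(g)=1_B(g^a)$ for almost every $(g,a)$. Hence $B$ agrees, up to a null set, with an internal conjugation-invariant set.
\end{proof}

\section{Lines and transport}\label{S:lines}

Put $\cG'=\cG\cap(S\times G)$. By Lemma \ref{L:prog}, fix $r\ge1$ with $\mu(\cG'[s,r])>0$. Let $\cA$ consist of those points of $\cG'[s,r]$ which lie in $\cG'[s,rn]$ for a set of $n$ of positive upper density. Lemma \ref{L:prog} applied to $\cG'[s,r]$, together with Fatou's lemma, gives $\mu(\cA)>0$. Let $\Gamma$ and $B$ be as in Proposition \ref{P:span}.

Let $\lambda_S$ agree with $\lambda$ on $S$ and vanish elsewhere. Let $\Phi$ be the countable $\Q$-vector space spanned by the sections $x\mapsto\lambda_S(\gamma x\gamma')$ with $\gamma,\gamma'$ in $\Gamma$. Let $K$ be the span of all atoms of members of $\Phi$. From now on, values are taken in $\bar Z=Z_\Q/K$, and we put
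\[
\Phi(x)=\{\phi(x)\mid\phi\in\Phi\}\subseteq\bar Z .
\]
Note that $\Phi(\gamma x\gamma')=\Phi(x)$. Applying \eqref{E:span} at every point of $\mathcal O_\Gamma(x,g)$, we obtain for almost every $(x,g)$ in $G\times B$ that
\begin{equation}\label{E:Phi}
\Phi(x)=\spn\{\lambda(x')\mid(x',g')\in\cA\cap\mathcal O_\Gamma(x,g)\}.
\end{equation}

\begin{remark}\label{R:unique}
By $(\mathrm M_s)$ and Lemma \ref{L:indep}, for almost every $(x,g)$, any $d+1$ of the spaces $\Phi(xg^{rj})$ are linearly independent. Suppose that two polynomials $\Z\to\bar Z$ of degree at most $d$ both take a value in $\Phi(xg^{rj})$ at each of the same $d+2$ integers $j$, and that they agree at one of these. Then they are equal. Indeed, the $d+2$ values of their difference satisfy a linear relation with non-zero coefficients, and one of its terms vanishes.
\end{remark}

\begin{definition}
A \emph{$g$-line through $(x,z)$} is a polynomial $P:\Z\to\bar Z$ of degree at most $d$ such that $P(0)=z$ and $P(j)\in\Phi(xg^{rj})$ for all $j$.
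\end{definition}

\begin{prop}\label{P:lines}
For almost every $(x,g)$ in $G\times B$ and every $z$ in $\Phi(x)$, there is a unique $g$-line through $(x,z)$.
\end{prop}
\begin{proof}
If $(x',g')$ lies in $\cA\cap\mathcal O_\Gamma(x,g)$, then $j\mapsto\lambda(x'g'^{rj})$ is a polynomial of degree at most $d$ on $|j|\le s$, with values in $\Phi(x'g'^{rj})=\Phi(xg^{rj})$. By \eqref{E:Phi} and linearity, each $z$ has a polynomial $P$ with $P(0)=z$ and $P(j)\in\Phi(xg^{rj})$ for $|j|\le s$. The same is true at the point $(xg^r,P(1))$. By Remark \ref{R:unique}, the polynomial obtained there is $P(\cdot+1)$, so $P(s+1)\in\Phi(xg^{r(s+1)})$. Continuing in both directions shows that $P$ is a line. Uniqueness is Remark \ref{R:unique}.
\end{proof}

The map $\tau_g:P(0)\mapsto P(1)$ is thus a linear isomorphism from $\Phi(x)$ to $\Phi(xg^r)$. It is the same map at all points of $\mathcal O_\Gamma(x,g)$. A \emph{finite family} is a choice of subsets $F(x,g)\subseteq\Phi(x)$ of bounded size, for $(x,g)$ in $G\times B$, such that each condition $\phi(x)\in F(x,g)$ is measurable and $\tau_gF(x,g)=F(xg^r,g)$ almost everywhere.

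\begin{lemma}\label{L:families}
There are countably many finite families whose union is $\Phi(x)$ for almost every $(x,g)$ in $G\times B$.
\end{lemma}
\begin{proof}
Equip $Y=\{(x,g,z)\mid g\in B,\ z\in\Phi(x)\}$ with $\mu$ on the base and counting measure on the fibers. It is $\sigma$-finite, and $(x,g,z)\mapsto(xg^r,g,\tau_gz)$ preserves the measure. The graph of $\lambda_S$ has finite measure in $Y$. By Birkhoff's theorem, the density $\delta(x,g,z)$ of those $j\ge1$ at which the line through $(x,z)$ takes the value $\lambda_S(xg^{rj})$ exists almost everywhere, and it is invariant. Distinct lines over the same $(x,g)$ never meet, so $\sum_z\delta(x,g,z)\le1$. Hence each $F_i(x,g)=\{z\mid\delta(x,g,z)>1/i\}$ is a finite family.

Suppose $(x,g)\in\cA$ and let $P$ be the line through $(x,\lambda(x))$. Whenever $(x,g)\in\cG'[s,rn]$, Remark \ref{R:unique} gives $P(n)=\lambda(xg^{rn})$. By the choice of $\cA$, the value $\lambda(x)$ lies in some $F_i(x,g)$. Finally, the translates $F_i(\gamma x\gamma',g^{\gamma'})$ are finite families, and so are their rational linear combinations. These cover $\Phi(x)$ by \eqref{E:Phi}.
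\end{proof}

Linear relations persist when they are transported along lines.

\begin{lemma}\label{L:transport}
For almost every $(x,u,v)$ in $G\times B\times B$ the following holds. Let $w_1,\ldots,w_p$ be words in $u$ and $v$, and let $z_j\in\Phi(xw_j)$ satisfy $\sum_jz_j=0$. Let $g$ be $u$ or $v$, and let $P_j$ be the $g$-line through $(xw_j,z_j)$. Then $\sum_jP_j=0$.
\end{lemma}
\begin{proof}
Say $g=v$. Each pair $(xw_j,v)$ is uniform in $G\times B$, so the lines exist. The map $(x,u,v)\mapsto(xv^r,v^{-r}uv^r,v)$ preserves the measure and changes $xw_j$ into $xw_jv^r$. Fix finite families $F^1,\ldots,F^p$. Together with $\tau_v$, this map acts on the tuples $(x,u,v,z_1,\ldots,z_p)$ with $z_j\in F^j(xw_j,v)$, and it preserves a finite measure. By Poincar\'e recurrence, almost every tuple with $\sum_jz_j=0$ returns infinitely often to this condition. So the polynomial $\sum_jP_j$ has infinitely many zeros. By Lemma \ref{L:families}, countably many choices of words and families cover all cases.
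\end{proof}

A line need not agree with $\lambda$, and lines arriving at the same point from different directions may take different values there. To obtain a single-valued polynomial, we fix the starting point and vary the direction within its conjugacy class. Put $\ell=2d+1$.

\begin{prop}\label{P:phase}
There is a measurable $\psi_0:G\to\R/\Z$, not almost everywhere constant, such that $t\mapsto\psi_0(av^{rt})$ has vanishing $\ell$-th differences for almost every $(a,v)$ in $G\times B$.
\end{prop}
\begin{proof}
For $(x,u)$ in $G\times B$, let $\zeta(x,u)=\tau_u\lambda_S(x)$, an element of $\Phi(xu^r)$.

\begin{claim*}
For almost every $(x,u,v)$ in $G\times B\times B$, the map $t\mapsto\zeta(x,v^{-rt}uv^{rt})$ is a polynomial of degree at most $2d$.
\end{claim*}
Start at $(x,\lambda_S(x))$. Follow the $v$-line for $i$ steps, then the $u$-line for $j$ steps, and then the $v$-line for $l$ steps. This yields $Q(i,j,l)$ in $\Phi(xv^{ri}u^{rj}v^{rl})$. By construction, $Q(\cdot,0,0)$, $Q(i,\cdot,0)$ and $Q(i,j,\cdot)$ have degree at most $d$. Having degree at most $d$ is a family of linear relations. Applying Lemma \ref{L:transport} first along $u$ and then along $v$, we see that $Q$ has degree at most $d$ in each variable. Since $Q(-t,0,t)=\lambda_S(x)$, the polynomial $j\mapsto Q(-t,j,t)$ is the $(v^{-rt}uv^{rt})$-line through $(x,\lambda_S(x))$. So $\zeta(x,v^{-rt}uv^{rt})=Q(-t,1,t)$, which proves the claim.

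\smallskip
If $(x,u^a)\in\cA$, then $\zeta(x,u^a)=\lambda(x(u^r)^a)$, and this value of $\lambda$ is almost surely not an atom by Lemma \ref{L:torsion}. By Corollary \ref{C:two}(b) and Lemma \ref{L:indep}, the set of $(x,u,a,a')$ with
\[
(x,u^a)\in\cA,\qquad(x,u^{a'})\in\cA\qquad\text{and}\qquad\zeta(x,u^a)=\zeta(x,u^{a'})
\]
is null. By Fubini we may fix $(x,u)$ so that the function $\zeta_0(a)=\zeta(x,u^a)$ has two properties. Its restriction to some set $A$ of positive measure has no atoms. And $t\mapsto\zeta_0(av^{rt})$ has vanishing $\ell$-th differences for almost every $(a,v)$ in $G\times B$. Moreover, $\zeta_0$ is given by sections on countably many measurable pieces.

Let $\epsilon>0$. Keeping finitely many pieces and clearing denominators, we find an internal $\phi:G\to Z$ which represents a positive integer multiple of $\zeta_0$ outside a set of measure $\epsilon$. The difference
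\[
\partial\phi(a,v)=\sum_{j=0}^\ell(-1)^j\binom\ell j\phi(av^{rj})
\]
has image in $K$ outside a subset of $G\times B$ of measure $(\ell+1)\epsilon$. As $K$ is countable, after replacing $\phi$ by a further multiple we may assume that $\partial\phi$ lies in a finite set $K_0\subseteq Z$ outside a set of measure $(\ell+2)\epsilon$. For small $\epsilon$, the function $\phi$ has no atoms on some internal set $A'$ of measure at least $\mu(A)/2$.

The internal characters $\chi$ of $Z$ with $|\chi-1|\le\epsilon$ on $K_0$ form an appreciable proportion of all characters, by the pigeonhole principle. On the other hand, $\E_a1_{A'}(a)\chi(\phi(a))\approx0$ for almost every $\chi$, as in Lemma \ref{L:indep}. So for some $\chi$ the function $f=\chi\circ\phi$ satisfies $|\E f|\le1-\mu(A)/3$, while its multiplicative $\ell$-th difference is within $O(\epsilon)$ of $1$ in $L^1(G\times B)$. By $\aleph_1$-saturation, one internal function $f$ of modulus $1$ satisfies these conditions for all $\epsilon$. Write its standard part as $\ee(\psi_0)$.
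\end{proof}

\section{Unipotence}\label{S:unip}

Consider the measurable functions $\psi:G\to\R/\Z$ such that $t\mapsto\psi(h^{rt}x)$ has vanishing $\ell$-th differences for almost every $(h,x)$ in $B\times G$. Let $V$ be the group of these functions, modulo those which are almost everywhere constant. The group $G$ acts on $V$ by $(a\psi)(x)=\psi(xa)$. Since $B$ is conjugation-invariant, $\psi_0$ is a non-zero element of $V$ by Remark \ref{R:sides}.

\begin{lemma}\label{L:gap}
If $\psi$ is non-zero in $V$, then $\int\ee(k\psi)\,d\mu=0$ for every $k\ne0$. In particular, $V$ is torsion-free.
\end{lemma}
\begin{proof}
By $(\mathrm M_2)$ and Birkhoff's theorem, for each $q\ge1$ and $k$, the average of $\ee(k\psi(h^{rqt}x))$ over $t$ equals $\int\ee(k\psi)\,d\mu$ for almost every $(h,x)$. By Weyl's theorem, a polynomial sequence in $\R/\Z$ is either periodic or equidistributed. If $t\mapsto\psi(h^{rt}x)$ has period $q$ on a subset of $B\times G$ of positive measure, then $|\int\ee(\psi)\,d\mu|=1$ and $\psi$ is constant. Otherwise it is almost always equidistributed, which gives the result.
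\end{proof}

\begin{remark}\label{R:internal}
Fix an internal lift of $\psi_0$ and integers $c_j$. By Lemma \ref{L:gap}, the element $\sum_jc_ja_j\psi_0$ vanishes in $V$ if and only if $|\E_x\ee(\sum_jc_j\psi_0(xa_j))|>1/2$. This is an internal condition on the $a_j$, and so is any statement obtained from it by quantifying over $G$.
\end{remark}

\begin{lemma}\label{L:zariski}
Let $U$ be an internal conull subset of $B$, and let $F:G\to V$ have an internal zero set of positive measure. Suppose that, for some $p$, the map $t\mapsto F(av^{rt})$ is a polynomial of degree at most $p$ for every $a$ in $G$ and every $v$ in $U$. Then $F$ vanishes identically.
\end{lemma}
\begin{proof}
Suppose that $A=\{a\mid F(a)\ne0\}$ is non-empty, and let $\delta=|A|/|G|$, which may be infinitesimal. If $a\in A$ and $v\in U$, then $av^{rt}\in A$ for all but at most $p$ values of $t$. For every $N$, Corollary \ref{C:two}(c) gives an infinitesimal $\iota$ with
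\[
(1-p/N)\,\delta\le\E_{t\in[N]}\E_{v\in U}\E_a1_A(a)1_A(av^{rt})\le\delta^2+\iota\delta .
\]
Dividing by $\delta$, we get $\mu(A)=1$. This contradicts the assumption on the zero set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:alg}]
Let $V_0$ be the $\Q$-span of the orbit of $\psi_0$ in $V\otimes\Q$. We show in three steps that every element of $G$ is unipotent on $V_0$. All the sets below are internal by Remark \ref{R:internal}.

\emph{Step 1: the set $U_1=\{v\in B\mid(v^r-1)^\ell V_0=0\}$ is conull in $B$.} The set $U_0=\{v\in B\mid(v^r-1)^\ell\psi_0=0\}$ is conull in $B$ by Proposition \ref{P:phase}. So, for almost every $v$ in $B$, almost all conjugates of $v$ lie in $U_0$. For such $v$, the function $F(a)=(v^r-1)^\ell a\psi_0$ vanishes almost everywhere. For $u$ in $U_0$, the map $t\mapsto u^{rt}\psi_0$ is a polynomial of degree less than $\ell$, hence so is $t\mapsto F(au^{rt})$ for every $a$. By Lemma \ref{L:zariski}, $F$ vanishes identically, that is, $v\in U_1$.

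\emph{Step 2: $(g^r-1)^\ell V_0=0$ for every $g$ in $G$.} For $v$ in $U_1$, the operator
\[
v^{rt}=\sum_{i<\ell}\binom ti(v^r-1)^i
\]
on $V_0$ is a polynomial in $t$. So $F(g)=(g^r-1)^\ell\psi_0$ is a polynomial of bounded degree along each sequence $gv^{rt}$. It vanishes on $U_0$, which has positive measure in $G$. By Lemma \ref{L:zariski}, it vanishes everywhere. Applying this to the conjugates of $g$ completes the step.

\emph{Step 3: the set $C=\{g\in G\mid(g-1)^\ell V_0=0\}$ is all of $G$.} Let $g\in C$ and $v\in U_1$. View $A(t)=gv^{rt}$ as a polynomial with coefficients in $\operatorname{End}(V_0)$. By Step 2,
\[
(A(t)-1)^\ell\,\big(1+A(t)+\cdots+A(t)^{r-1}\big)^\ell=0 .
\]
At $t=0$, the sum in the second factor is $r$ plus a nilpotent operator. It is therefore invertible in $\operatorname{End}(V_0)[[t]]$. Hence $(A(t)-1)^\ell=0$, and in particular $gv^r\in C$. Since $C$ is internal and contains $1$, it contains the internal subgroup generated by the elements $v^r$ with $v$ in $U_1$. This subgroup is $G$ by Corollary \ref{C:two}(c).

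Finally, let $N$ be the kernel of the action on $V_0$, an internal normal subgroup. If $N=G$, then $|\int\ee(\psi_0(xa)-\psi_0(x))\,d\mu(x)|=1$ for every $a$, which contradicts Fact \ref{F:gowers} and Lemma \ref{L:gap}. So $G/N$ is an ultraproduct of non-trivial finite perfect groups. By the Feit--Thompson theorem \cite{FT63}, it contains an involution. But a unipotent operator on a $\Q$-vector space cannot have order $2$. This contradiction proves the theorem.
\end{proof}

\section{Mixing and amalgamation}\label{S:final}

\begin{theorem}\label{T:ultra}
Every ultra-quasirandom group $G$ satisfies $(\mathrm U_s)$ and $(\mathrm M_k)$ for all $s$ and $k$. Moreover, given distinct integers $n_1,\ldots,n_k$ and bounded functions $f_j$, for almost every $g$ we have
\[
\E_x\prod_jf_j(xg^{n_j})\approx\prod_j\E f_j .
\]
\end{theorem}
\begin{proof}
Corollary \ref{C:two} gives $(\mathrm U_1)$ and $(\mathrm M_2)$. Suppose $s\ge2$ and that $(\mathrm U_{s-1})$ and $(\mathrm M_s)$ hold. Theorem \ref{T:alg} gives $(\mathrm A_s)$, Proposition \ref{P:lower} gives $(\mathrm U_s)$, and Proposition \ref{P:vN} gives $(\mathrm M_{s+1})$.

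For the last assertion, apply $(\mathrm M_k)$ to the functions $f_j\cdot\overline{f_j(a\,\cdot)}$ and use Fact \ref{F:gowers}:
\[
\E_g\Big|\E_x\prod_jf_j(xg^{n_j})\Big|^2\approx\E_a\prod_j\E_xf_j(x)\overline{f_j(ax)}\approx\prod_j|\E f_j|^2 .
\]
As a function of $g$, the average over $x$ thus has the stated mean and infinitesimal variance.
\end{proof}

\L o\'s's theorem turns this into a statement about finite groups, whose first part contains the Main Theorem.

\begin{cor}\label{C:finite}
Given distinct integers $n_1,\ldots,n_k$, an integer $s\ge1$ and $\epsilon>0$, there is some $D$ such that the following holds for every finite $D$-quasirandom group $G$ and all functions $f,f_1,\ldots,f_k$ from $G$ to the unit disc:
\begin{enumerate}[(a)]
\item $\E_g\big|\E_x\prod_jf_j(xg^{n_j})-\prod_j\E f_j\big|\le\epsilon$;
\item $\|f-\E f\|_s\le\epsilon$.
\end{enumerate}
\end{cor}
\begin{proof}
Otherwise choose a counterexample for each $D$. Their ultraproduct is ultra-quasirandom and contradicts Theorem \ref{T:ultra}.
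\end{proof}

To conclude, regard an ultra-quasirandom group as an ultraproduct of structures in a countable language expanding that of groups. Following \cite{MPP}, a complete type is \emph{weakly random} if all of its definable sets have positive measure.

\begin{theorem}\label{T:types}
Let $M$ be a countable elementary substructure of an ultra-quasirandom group $G$, and let $q,p_0,\ldots,p_{k-1}$ be weakly random types over $M$. There is a pair $(a,b)$, weakly random over $M$, such that $b$ realizes $q$ and $ab^i$ realizes $p_i$ for every $i<k$.
\end{theorem}
\begin{proof}
Given definable sets $B$ in $q$ and $A_i$ in $p_i$, the set of pairs $(x,g)$ with $g\in B$ and $xg^i\in A_i$ for all $i$ has measure $\mu(B)\prod_i\mu(A_i)>0$, by Theorem \ref{T:ultra}. So these conditions are finitely consistent with the complements of all $M$-definable null subsets of $G\times G$. There are countably many conditions in all, and $G$ is $\aleph_1$-saturated.
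\end{proof}

The rate of mixing remains undetermined by our argument. For $k=3$ it is polynomial in $D$, by \cite{BHR22}.

\begin{question}
Can the error in the Main Theorem be bounded by $C_kD^{-c_k}$ for every $k$, uniformly over all $D$-quasirandom groups?
\end{question}

\end{document}
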